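\documentclass[a4paper,10pt,reqno]{amsart}

\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{{\mathbb{C}}}
\newcommand{\RR}{{\mathbb{R}}}
\newcommand{\ZZ}{{\mathbb{Z}}}
\newcommand{\Aff}{{\mathbb{A}}}
\newcommand{\hol}{{\mathcal{O}}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\Log}{Log}

\title{An exotic affine space which is biholomorphic to $\CC^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For every $n \geq 9$ we give a smooth affine algebraic variety which is biholomorphic to $\CC^n$ and not isomorphic to affine $n$-space. This answers a question of Zaidenberg. The examples are cylinders over an explicit hypersurface in $\CC^5$, which is a holomorphic retract of $\CC^5$ but is not dominated by any polynomial map from an affine space. As an application, algebraic approximation of holomorphic maps can fail for a target which is biholomorphic to $\CC^n$.
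\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A smooth affine curve or surface which is biholomorphic to $\CC^n$ is isomorphic to the affine space $\Aff^n$; for surfaces this follows from a theorem of Ramanujam \cite{Ramanujam}. In each dimension $n \geq 3$ there are \emph{exotic affine spaces}, that is, smooth affine varieties which are diffeomorphic to $\RR^{2n}$ and not isomorphic to $\Aff^n$. Zaidenberg asked whether an exotic affine space can be biholomorphic to $\CC^n$; see \cite{Zaidenberg1}, \cite{Zaidenberg2} and the surveys \cite{KK}, \cite{FK}. We show that it can.

\begin{theorem*}[\ref{thm:main}]
The hypersurface
\[
X = \left\{ (x_1,x_2,u,v,y) \in \Aff^5 \,:\, u = 1 + y\,(x_1^2 + x_2^3 + u^7v^7) \right\}
\]
is smooth and has the following properties.
\begin{itemize}
\item[(a)] $X \times \CC^5$ is biholomorphic to $\CC^9$.
\item[(b)] There is no dominant morphism $\Aff^N \to X$, for any $N$.
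\end{itemize}
Hence, for every $n \geq 9$, the affine variety $X \times \Aff^{n-4}$ is biholomorphic to $\CC^n$ and not isomorphic to $\Aff^n$.
\end{theorem*}
By (b) these varieties remain exotic after multiplication with any affine space. We do not decide the question in the dimensions $3 \leq n \leq 8$.

\medskip

Biholomorphic varieties which are not isomorphic have been known since Serre's example of a second algebraic structure on $\CC^* \times \CC^*$, see \cite{Hartshorne}. The closest earlier result we know is due to Dubouloz, Moser-Jauslin and Poloni \cite{DMP}, who found two non-isomorphic exotic threefolds which are biholomorphic to each other. The best known candidate for Zaidenberg's question has been the Koras--Russell cubic. It is exotic by Makar-Limanov \cite{ML} and has the density property by Leuenberger \cite{Leuenberger}, but to our knowledge it is not known to be biholomorphic to $\CC^3$. A recent preprint of Gorai \cite{Gorai} gives a counterexample to the conjecture of T\'oth and Varolin, by which topology and the density property together would characterize $\CC^n$.

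As in the work of Iitaka and Fujita \cite{IitakaFujita} and of Zaidenberg \cite{Zaidenberg1}, our cylinders are exotic because their base is algebraically far from an affine space. The new point is that such a base can be very close to an affine space holomorphically:

\begin{theorem*}[\ref{thm:retract}]
The fourfold $X$ is a holomorphic retract of $\CC^5$, and so a contractible Oka manifold. It is not an algebraic retract of any affine space.
\end{theorem*}

\medskip

The analytic method comes from the work of Andrist and Wold \cite[Proposition 3.2]{AW} on proper maps of Riemann surfaces. To enlarge the domain of a map which has to stay off a holomorphically convex compact set, they thicken the image to a tube, contract inside the tube, approximate the contraction by an automorphism which hardly moves the compact set, and then apply the inverse automorphism. We use this procedure in Section \ref{sec:cut}, in the fibred form developed by Kusakabe \cite{Kusakabe3} and by Forstneri\v{c} and Wold \cite{FW1}, to stay off a real hypersurface of the divisor $x_1^2+x_2^3+u^7v^7=0$. Off this cut, $u$ has a logarithm along the divisor, and the logarithm produces the retraction. In Section \ref{sec:charts} we contract into a tube once more, and Anders\'en--Lempert theory turns the retraction into a biholomorphism.

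Three other known ideas enter. The variety $X$ is an affine modification of $\Aff^4$ in the sense of Kaliman and Zaidenberg \cite{KZ}. Logarithms along a divisor were used to construct entire maps by Buzzard and Lu \cite{BuzzardLu} and by Hanysz \cite{Hanysz}. The device of making an unbounded set compact by a change of coordinates at infinity, at the price of working with automorphisms which preserve a hyperplane, is due to Forstneri\v{c} and Wold \cite{FW2}.

\medskip

Finally, holomorphic maps into $\Aff^n$ can be approximated by polynomial maps. This property depends on the algebraic structure of the target:

\begin{theorem*}[\ref{thm:noapprox}]
For every $n \geq 9$ there is a smooth affine variety $Z$, biholomorphic to $\CC^n$, such that no holomorphic submersion from a ball in $\CC^N$ to $Z$ is a locally uniform limit of morphisms $\Aff^N \to Z$.
\end{theorem*}

\section{Automorphisms and Oka manifolds}
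\label{sec:prelim}

Our general reference for this section is Forstneri\v{c} \cite{Book}. We write $B_r$ for the open ball of radius $r$ about the origin in a complex Euclidean space. A domain $D \subset \CC^n$ is \emph{Runge} if the polynomials are dense in $\hol(D)$. The first result we need is the theorem of Anders\'en and Lempert \cite[Theorem 2.1]{AL}, stated for balls.

\begin{theorem}
\label{thm:AL}
Let $n \geq 2$. An injective holomorphic map $B_r \to \CC^n$ with Runge image is a locally uniform limit of holomorphic automorphisms of $\CC^n$.
\end{theorem}

The following fact underlies all of Anders\'en--Lempert theory, see \cite[Section 4.8]{Book}.

\begin{proposition}
\label{prop:flows}
Let $\mathcal{F}$ be a family of complete holomorphic vector fields on a complex manifold, closed under multiplication by complex numbers, and let $\Xi$ belong to the Lie algebra generated by $\mathcal{F}$. If the flow of $\Xi$ exists on a compact set $C$ for all times in $[0,1]$, then its time-one map is a uniform limit on $C$ of finite compositions of flow maps of fields in $\mathcal{F}$.
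\end{proposition}

We apply it on $\CC^N \times \CC^2$, with coordinates $\xi \in \CC^N$ and $\zeta = (s,w) \in \CC^2$. Let $\mathcal{F}$ consist of the fields
\begin{equation}
\label{eq:fields}
p(\xi)\, s^k \partial_w, \qquad p(\xi)\, s^k w\, \partial_w, \qquad p(\xi)\, w^l s\, \partial_s,
\end{equation}
where $k,l \geq 0$ and $p$ is a polynomial. They are complete. Their flows belong to the group $\mathcal{G}$ of those holomorphic automorphisms of $\CC^N \times \CC^2$ which leave the coordinate $\xi$ unchanged and map the hyperplane $\{s=0\}$ onto itself. Computations such as the next one go back to Varolin \cite{Varolin}.

\begin{lemma}
\label{lem:lie}
The Lie algebra generated by the fields \eqref{eq:fields} contains $s\,(P\,\partial_s + Q\,\partial_w)$ for all polynomials $P,Q$ on $\CC^N \times \CC^2$.
\end{lemma}

\begin{proof}
For $k,l \geq 0$ we have
\begin{align*}
[\,p\,s^k\partial_w,\; w^{l+1}s\,\partial_s\,] &= (l+1)\,p\,s^{k+1}w^l\partial_s - k\,p\,s^kw^{l+1}\partial_w, \\
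[\,p\,s^kw\,\partial_w,\; w^{l}s\,\partial_s\,] &= l\,p\,s^{k+1}w^l\partial_s - k\,p\,s^kw^{l+1}\partial_w .
\end{align*}
The difference is $p\,s^{k+1}w^l\partial_s$. For $k \geq 1$ either line then gives $p\,s^kw^{l+1}\partial_w$, and $p\,s^k\partial_w$ is one of the generators.
\end{proof}

\begin{definition}
A complex manifold $Y$ is an \emph{Oka manifold} if, for all $N$ and all compact convex sets $L \subset \CC^N$, each holomorphic map from a neighbourhood of $L$ to $Y$ is a uniform limit on $L$ of holomorphic maps $\CC^N \to Y$.
\end{definition}

We use the Oka principle with interpolation, see \cite[Theorem 5.4.4]{Book}.

\begin{theorem}
\label{thm:oka}
Let $Y$ be an Oka manifold and $X$ a closed complex submanifold of a Stein manifold $S$. If a holomorphic map $X \to Y$ extends continuously to $S$, then it extends holomorphically to $S$.
\end{theorem}

\begin{definition}
\label{def:spray}
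A holomorphic submersion $\pi : Y \to Y'$ \emph{has sprays over convex sets} if the following holds. For every compact convex set $L \subset \CC^N$ and every holomorphic map $f$ from a neighbourhood of $L$ to $Y$, there are a neighbourhood $V$ of $L$, a number $r$ and a holomorphic map $g : V \times \CC^r \to Y$ such that, for all $\xi \in V$, the map $g(\xi,\cdot)$ has values in the fibre of $\pi$ through $f(\xi)$, sends $0$ to $f(\xi)$, and is a submersion into this fibre at $0$.
\end{definition}

The next two criteria are due to Kusakabe. Part (a) combines the main theorem of \cite{Kusakabe2} with \cite[Corollary 4.1]{Kusakabe1}; it is Theorem 2.3 together with Lemma 5.1 in the arXiv version of \cite{Kusakabe3}. Part (b) is \cite[Theorem 1.4]{Kusakabe1}.

\begin{theorem}
\label{thm:kusakabe}
A complex manifold $Y$ is an Oka manifold in each of the following cases.
\begin{itemize}
\item[(a)] There are finitely many holomorphic submersions $\pi_j : Y \to Y_j$ having sprays over convex sets, such that the spaces $\ker \dd\pi_j$ span the tangent space of $Y$ at every point.
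\item[(b)] $Y$ is covered by open Oka subsets whose complements are closed complex subvarieties of $Y$.
\end{itemize}
\end{theorem}

\section{Approximating off a cut}
\label{sec:cut}

From now on we put
\[
\delta = x_1^2 + x_2^3 + u^7v^7, \qquad
\Sigma = \left\{ (x_1,x_2,u,v) \in \CC^4 \,:\, \delta = 0, \ u \in (-\infty,0] \right\}.
\]
The set $\Sigma$ is closed, and the principal branch of the logarithm of $u$ is defined near every point of $\{\delta = 0\} \setminus \Sigma$. This section is devoted to the following result.

\begin{proposition}
\label{prop:cut}
The domain $U = \CC^4 \setminus \Sigma$ is a contractible Oka manifold.
\end{proposition}

The Oka property will be derived from the next proposition, which is a version with variable fibres of a construction in \cite{FW2}. Note that the set $K$ is allowed to meet the hyperplane $\{s=0\}$.

\begin{proposition}
\label{prop:spray}
Let $L \subset \CC^N$ be a compact convex set with nonempty interior $L^\circ$, and let $f$ be a holomorphic map from a neighbourhood of $L$ to $\CC^* \times \CC$. Let $K \subset L \times \CC^2$ be a polynomially convex compact set which does not meet the graph of $f$. Then there is a holomorphic map $g : L^\circ \times \CC^2 \to \CC^* \times \CC$ such that for all $\xi \in L^\circ$:
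\begin{enumerate}
\item $g(\xi,0) = f(\xi)$, and the derivative of $g(\xi,\cdot)$ at $0$ is invertible,
\item $(\xi,g(\xi,t)) \notin K$ for all $t \in \CC^2$.
\end{enumerate}
\end{proposition}

We dispose of the topology first. It rests on the fact that the link of the singularity $x_1^2+x_2^3+z^7=0$ is an integral homology sphere, the exponents being pairwise coprime; see Brieskorn \cite{Brieskorn}.

\begin{lemma}
\label{lem:contractible}
The domain $U$ is contractible.
\end{lemma}

\begin{proof}
The set $\Sigma$ is semialgebraic of real dimension $5$ in $\RR^8$. By general position, $U$ is connected and simply connected. In view of Alexander duality and the theorems of Hurewicz and Whitehead, it is enough to show that the integral cohomology with compact supports $H^*_c(\Sigma)$ vanishes.

Put $\Sigma_0 = \Sigma \cap \{u=0\}$ and $\Sigma_1 = \Sigma \setminus \Sigma_0$. The closed subset $\Sigma_0$ is the product of the curve $x_1^2+x_2^3=0$ with the $v$-line, so it is homeomorphic to $\RR^4$. The substitution $z=uv$ identifies $\Sigma_1$ with $(-\infty,0) \times \Delta$, where
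\[
\Delta = \{ x_1^2+x_2^3+z^7 = 0 \} \subset \CC^3
\]
is an open cone over a homology $3$-sphere. Thus the only nonzero groups of these two spaces are $H^4_c(\Sigma_0) = \ZZ$ and $H^5_c(\Sigma_1) = \ZZ$. It remains to see that the connecting map $H^4_c(\Sigma_0) \to H^5_c(\Sigma_1)$ is an isomorphism.

Near the point $(1,-1,0,0)$ the equation $\delta=0$ can be solved for $x_1$. Hence $\Sigma$ has an open subset $O$ homeomorphic to a closed half-space in $\RR^5$, with boundary $O_0 = O \cap \Sigma_0$ and interior $O_1 = O \cap \Sigma_1$. As $H_c^*(O)=0$, the connecting map $H^4_c(O_0) \to H^5_c(O_1)$ is an isomorphism. The natural map $H^4_c(O_0) \to H^4_c(\Sigma_0)$ is an isomorphism. So is $H^5_c(O_1) \to H^5_c(\Sigma_1)$, because $\Sigma_1$ is a connected orientable $5$-manifold outside a closed line. The claim follows by naturality.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:spray}] \hfill \\
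Let $V$ be a convex open neighbourhood of $L$ on which $f=(f_1,f_2)$ is defined. The functions $s-f_1(\xi)$ and $w-f_2(\xi)$ have no common zero on $K$, so they generate the unit ideal on a Stein neighbourhood of $K$. Approximating the coefficients by polynomials, we get $h \in \hol(V \times \CC^2)$ which vanishes on the graph of $f$ and satisfies $|h-1|<1/4$ on $K$.

Choose a compact convex neighbourhood $L_0 \subset V$ of $L$, and $\varepsilon>0$ so small that $|h|<1/4$ and $s \neq 0$ on the tube
\[
T_0 = \{ (\xi,\zeta) : \xi \in L_0, \ |\zeta - f(\xi)| \leq 2\varepsilon \}.
\]
Let $K_0$ be a polynomially convex compact neighbourhood of $K$ on which $|h-1|<1/4$. The sets $T_0$ and $K_0$ are polynomially convex, and $h$ maps them into disjoint discs. Since $h$ is a locally uniform limit of polynomials, $T_0 \cup K_0$ is polynomially convex. We also fix compact sets $K_1,K_2$ with $K \subset K_2^\circ$, $K_2 \subset K_1^\circ$ and $K_1 \subset K_0^\circ$, and put
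\[
T_1 = \{ \xi \in L, \ |\zeta - f(\xi)| \leq \varepsilon \}, \qquad
T_2 = \{ \xi \in L, \ |\zeta - f(\xi)| \leq \varepsilon/2 \}.
\]

\medskip

We now approximate the contraction
\[
c(\xi,\zeta) = \left(\xi, \, f(\xi) + \tfrac12 (\zeta - f(\xi)) \right)
\]
of the tube by automorphisms. Let $\Xi$ be the vector field in the $\zeta$-directions which equals $-(\log 2)(\zeta - f(\xi))$ near $T_0$ and vanishes near $K_0$. Its flow maps $T_1 \cup K_1$ into itself, and its time-one map is $c$ on $T_1$ and the identity on $K_1$. The field $\Xi/s$ is holomorphic near $T_0 \cup K_0$. By the Oka--Weil theorem, $\Xi$ is therefore a uniform limit on $T_0 \cup K_0$ of fields as in Lemma \ref{lem:lie}. Their time-one maps converge to that of $\Xi$ on $T_1 \cup K_1$. Proposition \ref{prop:flows} now gives, for every $\eta>0$, an automorphism $\Phi \in \mathcal{G}$ with
\begin{equation}
\label{eq:Phi}
|\Phi - c| < \eta \ \text{ on } T_1, \qquad |\Phi - \id| < \eta \ \text{ on } K_1 .
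\end{equation}
If $\eta \leq \varepsilon/4$, then Brouwer's theorem, applied in each fibre, shows that
\begin{equation}
\label{eq:Phiinv}
|\Phi^{-1} \circ c - \id| \leq 2\eta \ \text{ on } T_2 .
\end{equation}

\medskip

Fix $\kappa>0$. We choose inductively $\Phi_j \in \mathcal{G}$ satisfying \eqref{eq:Phi} with numbers $\eta_j$. Put $\Psi_0=\id$ and $\Psi_j = \Phi_j \circ \dots \circ \Phi_1$, and define $g_j : V \times \CC^2 \to \CC^2$ by
\[
(\xi,g_j(\xi,t)) = \Psi_j^{-1}\left(\xi, f(\xi)+2^{-j}t\right).
\]
If $\xi \in L$ and $|t| \leq 2^{j-2}\varepsilon$, then $q = (\xi,f(\xi)+2^{1-j}t)$ lies in $T_2$, and
\[
(\xi,g_{j-1}(\xi,t)) = \Psi_{j-1}^{-1}(q), \qquad
(\xi,g_{j}(\xi,t)) = \Psi_{j-1}^{-1}\left(\Phi_j^{-1}(c(q))\right).
\]
By \eqref{eq:Phiinv} we can take $\eta_j$ so small, depending on $\Psi_{j-1}$, that $|g_j-g_{j-1}| < 2^{-j}\kappa$ for these $(\xi,t)$. We also require that $\sum_j \eta_j$ be smaller than the distance from $K_2$ to the complement of $K_1$. Then $\Psi_j(K_2) \subset K_1$ for all $j$.

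The maps $g_j$ converge locally uniformly on $L^\circ \times \CC^2$ to a holomorphic map $g$, and
\begin{equation}
\label{eq:close}
|g(\xi,t) - f(\xi) - t| < \kappa \quad \text{for } |t| \leq \varepsilon/2 .
\end{equation}
The tube $T_1$ is disjoint from $K_1 \cup \{s=0\}$. Hence $(\xi,g_j(\xi,t)) \notin K_2 \cup \{s=0\}$ for $\xi \in L$ and $|t| \leq 2^j\varepsilon$. As $K_2$ is a neighbourhood of $K$, this gives (2). For small $\kappa$ the first component of $g$ is not identically zero by \eqref{eq:close}, so by Hurwitz's theorem it has no zeros.

Finally, for small $\kappa$ it follows from \eqref{eq:close} and the Cauchy estimates that the equation $g(\xi,t)=f(\xi)$ has a unique solution $t=t(\xi)$ in $B_{\varepsilon/4}$, and that $\partial_t g$ is invertible there. This solution is holomorphic in $\xi$. Replacing $g(\xi,t)$ by $g(\xi,t+t(\xi))$ we obtain (1).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cut}]
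By Lemma \ref{lem:contractible} and Theorem \ref{thm:kusakabe}(b), it suffices to prove that $U_a = U \cap \{u \neq a\}$ is an Oka manifold for $a=1,2$.
\begin{enumerate}
\item We use three systems of polynomial coordinates $(b,u,q) \in \CC^2 \times \CC \times \CC$ on $\CC^4$:
\[
b=(x_2,v),\ q=x_1; \qquad b=(x_1,v),\ q=x_2; \qquad b=(x_1,x_2-v^3),\ q=v .
\]
In each of them $\delta$ is monic in $q$, of degree $e=2$, $3$ and $9$ respectively, and its coefficients have degree at most $7$ in $u$. The fibres of the three maps $b$ are all tangent to $\partial_u$, and they are tangent to $\partial_{x_1}$, $\partial_{x_2}$ and $\partial_v+3v^2\partial_{x_2}$ respectively. These fields span every tangent space. By Theorem \ref{thm:kusakabe}(a), we only have to show that each of the submersions $b : U_a \to \CC^2$ has sprays over convex sets.

\item Fix one of the three systems and put
\[
s = \frac{1}{u-a}, \qquad w = s^7q .
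\]
Then $(b,s,w)$ maps $\{u \neq a\}$ biholomorphically onto $\CC^2 \times \CC^* \times \CC$. By the bound on the degrees in $u$, the function $P=s^{7e}\delta$ is a polynomial in $(b,s,w)$ which is monic in $w$. The ray $u \leq 0$ corresponds to $-1/a \leq s<0$. With $I=[-1/a,0]$ we thus have
\[
U_a = \left(\CC^2 \times \CC^* \times \CC\right) \setminus \{ P=0,\ s \in I \}.
\]

\item Let $(\beta,f)$ be a holomorphic map to $U_a$, where $\beta$ is the $b$-component, defined on a convex open neighbourhood $V$ of a compact convex set in $\CC^N$. Let $L \subset V$ be a compact convex neighbourhood of that set, and define
\[
K = \{ (\xi,s,w) \in L \times I \times \CC \,:\, P(\beta(\xi),s,w)=0 \}.
\]
This set does not meet the graph of $f$, and it is compact since $P$ is monic in $w$. It is polynomially convex, because $L \times I \times \CC$ is convex and $P(\beta(\xi),s,w)$ is a locally uniform limit of polynomials on $V \times \CC^2$. Let $g$ be given by Proposition \ref{prop:spray}. Then $(\xi,t) \mapsto (\beta(\xi),g(\xi,t))$ maps $L^\circ \times \CC^2$ into $U_a$ and satisfies Definition \ref{def:spray}. \qedhere
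\end{enumerate}
\end{proof}

\section{Approximating by large charts}
\label{sec:charts}

Here we pass from a retraction to a biholomorphism.

\begin{proposition}
\label{prop:stable}
Let $X \subset \CC^m$ be a closed complex submanifold of dimension $d \geq 1$. If there is a holomorphic retraction $\rho : \CC^m \to X$, then $X \times \CC^m$ is biholomorphic to $\CC^{d+m}$.
\end{proposition}

\begin{definition}
A \emph{global chart} of an $n$-dimensional complex manifold $M$ is a pair $(\Theta,W)$, where $\Theta : M \to \CC^n$ is holomorphic and $W \subset M$ is an open set which $\Theta$ maps biholomorphically onto a convex domain.
\end{definition}

The following criterion is a variant of Wold's theorem \cite{Wold} that an increasing union of Runge copies of $\CC^n$ is biholomorphic to $\CC^n$.

\begin{lemma}
\label{lem:recognize}
Let $M$ be a connected, second countable complex manifold of dimension $n \geq 2$. Assume that for every compact set $C \subset M$ there is an injective holomorphic map $\alpha$ from a neighbourhood of $C$ to $\CC^n$ with the following property: for every compact set $C' \subset \CC^n$ and every $\eta>0$ there is a global chart $(\Theta,W)$ such that
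\begin{equation}
\label{eq:chart}
C \subset W, \qquad C' \subset \Theta(W), \qquad |\Theta-\alpha|<\eta \ \text{ on } C .
\end{equation}
Then $M$ is biholomorphic to $\CC^n$.
\end{lemma}

\begin{proof}
Let $L_1 \subset L_2 \subset \cdots$ be compact sets whose interiors cover $M$, and put $W_0=\emptyset$. We construct global charts $(\Theta_j,W_j)$, $j \geq 1$, with $W_j$ relatively compact and $\Theta_j(W_j)=B_{r_j}$, $r_j \geq j+1$, such that the compact sets $C_j = \{q \in W_j : |\Theta_j(q)| \leq r_j-1\}$ satisfy
\begin{equation}
\label{eq:induction}
L_j \cup \overline{W_{j-1}} \subset C_j, \qquad |\Theta_{j+1}-\Theta_j| < 2^{-j} \ \text{ on } C_j .
\end{equation}

Suppose that $(\Theta_j,W_j)$ has been found, and let $\psi : B_{r_j} \to W_j$ be the inverse of $\Theta_j|_{W_j}$. Take $\alpha$ for the compact set $C = L_{j+1} \cup \overline{W_j}$. If $(\Theta,W)$ is a global chart with $C \subset W$, then $\Theta(W_j)$ is Runge. Indeed, a holomorphic function on $\Theta(W_j)$ can be approximated by polynomials in the components of $\Theta_j \circ (\Theta|_W)^{-1}$, and these components are holomorphic on the convex domain $\Theta(W)$. By Theorem \ref{thm:AL}, the map $\Theta \circ \psi$ is a locally uniform limit of automorphisms of $\CC^n$. By \eqref{eq:chart} the same is true of the injective map $\alpha \circ \psi$. Hence there is an automorphism $A$ with
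\[
|A^{-1} \circ \alpha \circ \psi - \id| < 2^{-j-1} \quad \text{on } \overline{B_{r_j-1}} .
\]
Choose $r_{j+1} \geq j+2$ with $A^{-1}(\alpha(C)) \subset B_{r_{j+1}-1}$. Now take $(\Theta,W)$ as in \eqref{eq:chart} for $C'=A(\overline{B_{r_{j+1}}})$, and put
\[
\Theta_{j+1}=A^{-1} \circ \Theta, \qquad W_{j+1}=\{q \in W : |\Theta_{j+1}(q)|<r_{j+1}\}.
\]
If $\eta$ is small enough, this chart has the required properties. The first chart is obtained in the same way from $C=L_1$ and $A=\id$.

By \eqref{eq:induction} the maps $\Theta_j$ converge locally uniformly to a holomorphic map $\Theta_\infty : M \to \CC^n$, and $|\Theta_\infty-\Theta_j| \leq 1$ on $C_j$. By Brouwer's theorem, $\Theta_\infty(C_j)$ contains $B_{r_j-2}$ for $j \geq 2$. So $\Theta_\infty$ is surjective, and in particular its Jacobian does not vanish identically. On each relatively compact open set it is a limit of injective holomorphic maps. Hence it is injective by Hurwitz's theorem.
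\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:stable}] \hfill \\We verify the hypothesis of Lemma \ref{lem:recognize} for $M = X \times \CC^m$. The plan is to contract a given compact set into a thin tube around the submanifold
\[
E = \{ (\rho(w),w) : w \in \CC^m \} \subset M,
\]
which is a copy of $\CC^m$.

For $x \in X$ the map $\dd\rho_x$ is a projection of $\CC^m$ onto $T_xX$. The Stein manifold $X$ is contractible, being a retract of $\CC^m$. By the Oka--Grauert principle there are linear isomorphisms
\[
G(x) : \CC^{m-d} \to \ker \dd\rho_x, \qquad G'(x) : \CC^d \to T_xX
\]
which depend holomorphically on $x \in X$.

\medskip

We first describe the tubes. Put $\Lambda(x)=G'(x)^{-1} \circ \dd\rho_x$ and define $\Theta=(\Theta',\Theta'') : M \to \CC^m \times \CC^d$ by
\[
\Theta(x,w) = \left( w, \ \Lambda(\rho(w))\,(x-\rho(w)) \right).
\]
This map sends $E$ biholomorphically onto $\CC^m \times \{0\}$, and its differential is invertible along $E$. It is therefore injective near each compact subset of $E$. So for every $R>0$ there are $\kappa_R>0$ and an open set $T_R \supset E \cap \{|w|<R\}$ which $\Theta$ maps biholomorphically onto $B_R \times B_{\kappa_R}$.

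\medskip

Next we construct the contractions. The biholomorphic map
\[
(x,\nu,t) \longmapsto (x, \ x+G(x)\nu+G'(x)t)
\]
identifies $M$ with $Y \times \CC^d$, where $Y=X \times \CC^{m-d}$. We write $p=(x,\nu)$ for the points of $Y$. In these coordinates $E$ contains $X \times \{0\} \times \{0\}$. The tangent vectors of $E$ at such a point have the form $(\dd\rho_x\lambda,\lambda)$ in the original coordinates, and $\lambda-\dd\rho_x\lambda \in \ker \dd\rho_x$. So $E$ is tangent there to $Y \times \{0\}$. By the implicit function theorem, there is a holomorphic map $\varphi$ from a neighbourhood of $X \times \{0\}$ in $Y$ to $\CC^d$ whose graph is an open subset of $E$.

Let $C \subset M$ be compact. Choose a relatively compact Runge domain $X' \subset X$ containing the projection of $C$ to $X$, and $r>0$ such that $\varphi$ is defined on $O=X' \times B_r$. The hypothesis of Lemma \ref{lem:recognize} holds for $C$ if it holds for the image of $C$ under an automorphism of $M$. After rescaling $\nu$ we may thus assume that $C \subset O' \times \CC^d$ with an open set $O'$ relatively compact in $O$. Since $O$ is Runge in $Y$, for every $\varepsilon>0$ there is a holomorphic map $\varphi_\varepsilon : Y \to \CC^d$ with $|\varphi_\varepsilon-\varphi| \leq \varepsilon^2$ on $O'$. Define an automorphism of $M$ and a holomorphic map $M \to \CC^{m+d}$ by
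\[
S_\varepsilon(p,t) = (p,\ \varphi_\varepsilon(p)+\varepsilon t), \qquad
\Theta_\varepsilon = \left(\Theta',\ \varepsilon^{-1}\Theta''\right) \circ S_\varepsilon .
\]
We have $\Theta''(p,\varphi(p))=0$. By Taylor's formula, as $\varepsilon \to 0$ the maps $\Theta_\varepsilon$ converge locally uniformly on $O' \times \CC^d$ to
\[
\alpha(p,t) = \left( \Theta'(p,\varphi(p)), \ \partial_t\Theta''(p,\varphi(p))\,t \right).
\]
The matrix $\partial_t\Theta''(p,\varphi(p))$ is invertible, because $\ker \dd\Theta''$ is the tangent space of the graph of $\varphi$. Also $\Theta'$ is injective on $E$. Hence $\alpha$ is injective.

\medskip

Given a compact set $C' \subset \CC^{m+d}$, choose $R$ with $C' \cup \alpha(C) \subset B_R \times B_R$. For $\varepsilon R \leq \kappa_R$ the map $\Theta_\varepsilon$ sends
\[
W_\varepsilon = S_\varepsilon^{-1}\left( T_R \cap \{|\Theta''|<\varepsilon R\} \right)
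\]
biholomorphically onto $B_R \times B_R$. As $\varepsilon \to 0$, the sets $S_\varepsilon(C)$ converge to a compact subset of $E \cap \{|w|<R\}$. So for small $\varepsilon$ we have both $S_\varepsilon(C) \subset T_R$ and $\Theta_\varepsilon(C) \subset B_R \times B_R$, which means that $C \subset W_\varepsilon$. Thus the global chart $(\Theta_\varepsilon,W_\varepsilon)$ satisfies \eqref{eq:chart} for all sufficiently small $\varepsilon$.
\end{proof}

\section{Main theorem and Applications}

\begin{theorem}
\label{thm:main}
The hypersurface
\[
X = \left\{ (x_1,x_2,u,v,y) \in \Aff^5 \,:\, u = 1 + y\,(x_1^2 + x_2^3 + u^7v^7) \right\}
\]
is smooth and has the following properties.
\begin{itemize}
\item[(a)] $X \times \CC^5$ is biholomorphic to $\CC^9$.
\item[(b)] There is no dominant morphism $\Aff^N \to X$, for any $N$.
\end{itemize}
Hence, for every $n \geq 9$, the affine variety $X \times \Aff^{n-4}$ is biholomorphic to $\CC^n$ and not isomorphic to $\Aff^n$.
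\end{theorem}

Part (a) is obtained from Propositions \ref{prop:cut} and \ref{prop:stable}; the link between them is that $\delta$ is unchanged under $(u,v) \mapsto (\lambda^{-1}u,\lambda v)$. Part (b) is a degree count in the manner of the Mason--Stothers theorem. It uses the following observation: if $g_1,\dots,g_4$ are polynomials on $\CC^4$ with nonzero Jacobian determinant, then
\begin{equation}
\label{eq:degree}
\deg \det\left( \partial g_i/\partial t_j \right) \leq \deg g_1 + \dots + \deg g_4 - 4 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}] \hfill
\begin{itemize}
\item[1.]
Put $F=1-u+y\delta$, so that $X=\{F=0\}$ and $\partial_yF=\delta$. At a point of $X$ with $\delta=0$ we have $u=1$, and hence
\[
(u\partial_u-v\partial_v)F=-u=-1 .
\]
Thus $\dd F$ has no zeros on $X$, and $X$ is smooth of dimension $4$. The set $X \cap \{\delta=0\}$ is isomorphic to $\Delta \times \CC$, with $\Delta$ as in the proof of Lemma \ref{lem:contractible}. It has dimension $3$, so $X \cap \{\delta \neq 0\}$ is dense in $X$. The latter set is a graph over $\CC^4 \setminus \{\delta=0\}$, so $X$ is irreducible.

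\medskip

\item[2.]
Let $\sigma : X \to \CC^4$ be the projection which forgets $y$. Since $u=1$ on $X \cap \{\delta=0\}$, we have $\sigma(X) \subset U$. By Proposition \ref{prop:cut} the manifold $U$ is contractible, so $\sigma$ extends to a continuous map $\CC^5 \to U$. As $U$ is an Oka manifold, Theorem \ref{thm:oka} gives a holomorphic extension
\[
H=(\tilde x_1,\tilde x_2,\tilde u,\tilde v) : \CC^5 \to U, \qquad H|_X=\sigma .
\]
Put $\tilde\delta=\delta \circ H$. This function restricts to $\delta$ on $X$, so it is not identically zero.

\medskip

\item[3.]
On $\{\tilde\delta=0\}$ we have $\tilde u \notin (-\infty,0]$. Hence the principal logarithm $\Log \tilde u$ is holomorphic near this set, and it defines a global section of the sheaf $\hol/(\tilde\delta)$ on $\CC^5$. By Cartan's Theorem B there is an entire function $\ell_0$ such that $\ell_0-\Log\tilde u$ is divisible by $\tilde\delta$ near every zero of $\tilde\delta$.

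On $X$, near a zero of $\delta$, the function $\Log\tilde u=\Log(1+y\delta)$ is divisible by $\delta$. Therefore $\ell_0|_X/\delta$ is holomorphic on $X$. Extend it to an entire function $k$ on $\CC^5$ and put $\ell=\ell_0-\tilde\delta k$. Then $\ell$ vanishes on $X$, and $\ell-\Log\tilde u$ is still divisible by $\tilde\delta$ near the zeros of $\tilde\delta$. It follows that
\[
\tilde y = \frac{\tilde u\,e^{-\ell}-1}{\tilde\delta}
\]
is entire. Define
\[
\rho=\left(\tilde x_1,\ \tilde x_2,\ \tilde u\,e^{-\ell},\ \tilde v\,e^{\ell},\ \tilde y\right) : \CC^5 \to \CC^5 .
\]
Since $\delta$ depends on $u$ and $v$ only through $uv$, we have $\delta \circ \rho=\tilde\delta$. The definition of $\tilde y$ then says that $F \circ \rho=0$. On $X \cap \{\delta \neq 0\}$ we have $\ell=0$ and $\tilde y=(u-1)/\delta=y$, so $\rho$ is the identity there, and by density on all of $X$. Thus $\rho$ is a holomorphic retraction of $\CC^5$ onto $X$. Now (a) follows from Proposition \ref{prop:stable}.

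\medskip

\item[4.]
Suppose that there is a dominant morphism $\phi : \Aff^N \to X$. Its differential has rank $4$ at some point. After restricting to a suitable affine subspace through this point we may assume that $N=4$. The form
\[
\Omega=\frac{\dd x_1 \wedge \dd x_2 \wedge \dd v \wedge \dd u}{\delta}
\]
is, up to sign, the Poincar\'e residue associated with $F$, because $\partial_yF=\delta$. So it is regular and nowhere zero on $X$, and
\[
\phi^*\Omega=J\,\dd t_1 \wedge \dots \wedge \dd t_4
\]
with a nonzero polynomial $J$. Put $z=uv$. Then $\delta=x_1^2+x_2^3+z^7$ and $\dd x_1 \wedge \dd x_2 \wedge \dd z \wedge \dd u=u\delta\,\Omega$. Consequently
\begin{align*}
\dd\delta \wedge \dd x_2 \wedge \dd z \wedge \dd u &= 2x_1\,u\delta\,\Omega, \\
\dd x_1 \wedge \dd\delta \wedge \dd z \wedge \dd u &= 3x_2^2\,u\delta\,\Omega, \\
\dd x_1 \wedge \dd x_2 \wedge \dd\delta \wedge \dd u &= 7z^6\,u\delta\,\Omega .
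\end{align*}
The pullbacks by $\phi$ of $x_1,x_2,z,u,\delta$ are nonzero polynomials. Let $d_1,d_2,d_3$ be the degrees of the first three, and put $D=d_1+d_2+d_3$. Pull back the three identities and apply \eqref{eq:degree}. The degrees of $u$ and $\delta$ cancel, and since $\deg J \geq 0$ we get
\[
d_1<d_2+d_3, \qquad 2d_2<d_1+d_3, \qquad 6d_3<d_1+d_2 .
\]
That is, $2d_1<D$, $3d_2<D$ and $7d_3<D$. Hence
\[
D<\left(\tfrac12+\tfrac13+\tfrac17\right)D=\tfrac{41}{42}\,D,
\]
which is impossible for $D \geq 0$. This proves (b).

\medskip

\item[5.]
For $n \geq 9$ the variety $X \times \Aff^{n-4}$ is biholomorphic to $\CC^n$ by (a). An isomorphism $\Aff^n \to X \times \Aff^{n-4}$, followed by the projection to $X$, would contradict (b). \qedhere
\end{itemize}
\end{proof}

\begin{remark}
The exponents $2,3,7$ play two roles. They are pairwise coprime, which makes $U$ contractible, and the sum of their reciprocals is less than $1$, which gives (b). The holomorphic construction escapes the degree count only through the transcendental factor $e^{\ell}$ and the transcendental map $H$.
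\end{remark}

The proof also separates holomorphic from algebraic retracts.

\begin{theorem}
\label{thm:retract}
The fourfold $X$ is a holomorphic retract of $\CC^5$, and so a contractible Oka manifold. It is not an algebraic retract of any affine space.
\end{theorem}

\begin{proof}
The retraction $\rho$ was constructed in step 3 above. To approximate a holomorphic map into $X$ on a compact convex set, approximate it by a polynomial map into $\CC^5$ and compose with $\rho$. An algebraic retraction would be a dominant morphism, which Theorem \ref{thm:main}(b) excludes.
\end{proof}

For the same reason, polynomial approximation has no counterpart for the exotic algebraic structure.

\begin{theorem}
\label{thm:noapprox}
For every $n \geq 9$ there is a smooth affine variety $Z$, biholomorphic to $\CC^n$, such that no holomorphic submersion from a ball in $\CC^N$ to $Z$ is a locally uniform limit of morphisms $\Aff^N \to Z$.
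\end{theorem}

\begin{proof}
Take $Z=X \times \Aff^{n-4}$. A morphism which is close enough to a submersion near the centre of the ball is itself a submersion at the centre, and so is dominant. Its composition with the projection to $X$ contradicts Theorem \ref{thm:main}(b).
\end{proof}

\end{document}
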